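# δ-stable minimal surfaces in ℝ³ below Kawai's threshold, and a conjecture of Meeks, Pérez and Ros

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimal surface is δ-stable if $-\Delta-\delta|A|^2\ge0$. We prove that a complete embedded minimal surface in a complete flat 3-manifold that is δ-stable for *some* $\delta>0$ is totally geodesic. This was conjectured by Meeks, Pérez and Ros in 2006, and was known for $\delta>1/16$ and for finite genus. For immersed surfaces in $\mathbb R^3$ we show that Kawai's threshold $1/8$ is not optimal.

## 1. Introduction

Surfaces are connected and, unless stated otherwise, have no boundary. "Embedded" means injectively immersed; properness is not assumed. A minimal surface $\Sigma$ in a flat 3-manifold is **δ-stable** if

$$\delta\int_\Sigma|A|^2\varphi^2\le\int_\Sigma|\nabla\varphi|^2\tag{1.1}$$

for all compactly supported Lipschitz functions $\varphi$. For two-sided surfaces, $\delta=1$ is the usual stability, and the condition weakens as δ decreases. Since $|A|^2=-2K$, (1.1) says that $-\Delta+aK\ge0$ with $a=2\delta$. This is called $a$-stability in [MPR1, MPR2].

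### Previous results

Complete two-sided stable minimal surfaces in $\mathbb R^3$ are flat, by do Carmo–Peng [dCP], Fischer-Colbrie–Schoen [FS] and Pogorelov [P]. Stryker [S] recently gave a spinor proof. The theorem is now known in $\mathbb R^{n+1}$ for all $n\le6$ [CL, CLMS, M, HLW2], and it is false for larger $n$. Here we ask how far the stability hypothesis can be weakened in $\mathbb R^3$. The best previous results known to me are the following.

* **Immersed surfaces.** Kawai [K] proved flatness for $\delta>1/8$. Bérard and Castillon [BC] reach $\delta\le1/8$ under additional area growth hypotheses. For general metrics of nonpositive curvature $1/8$ is a true barrier, since $-\Delta+\frac14K\ge0$ on the hyperbolic plane.
* **Embedded surfaces.** Meeks, Pérez and Ros [MPR1, Conjecture 1.7] conjectured that, for every $\delta>0$, a complete two-sided embedded δ-stable minimal surface in a complete flat 3-manifold is totally geodesic. They proved this for finite genus [MPR1], and later treated $\delta>1/16$ with arbitrary topology [MPR2, Theorem 4.4]. See also the introduction of [HLW1].

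### New results

**Theorem A.** *Let $\delta>0$. Every complete embedded δ-stable minimal surface in a complete flat 3-manifold is totally geodesic. In particular, in $\mathbb R^3$ it is a plane.*

**Theorem B.** *Every complete δ-stable minimal immersion $\Sigma^2\to\mathbb R^3$ with $\delta\ge\frac18-10^{-12}$ is flat.*

**Theorem C.** *Let $\delta>0$.*

1. *There is a constant $C(\delta)$ with the following property. If $\Sigma\subset\mathbb R^3$ is an embedded δ-stable minimal surface and the intrinsic ball of radius $r$ about $p$ has compact closure in $\Sigma$, then $|A|(p)\le C(\delta)/r$.*
2. *A complete embedded minimal surface in $\mathbb R^3$ with compact, possibly empty, boundary that is δ-stable outside a compact set has finite total curvature.*

Theorem A proves the conjecture, and its range of δ is optimal. Embeddedness cannot be dropped: the universal cover of a doubly periodic Scherk surface is δ-stable for some $\delta>0$ (see [MPR1, Lemma 6.3] and [MPR2, §4]). So the optimal threshold for immersions is positive. Theorem B shows that it is strictly less than $1/8$. We do not determine this threshold, and the number $10^{-12}$ has not been optimized.

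The idea for Theorem A is as follows. δ-stability prevents curvature from concentrating at small scales. Embeddedness then forces most curved sheets to have a very close parallel neighbour. This upgrades δ-stability to $\frac12$-stability up to a small error, which is enough for Pogorelov's argument. The fact that close sheets are almost stable is an idea of Colding and Minicozzi [CM]. The new point is to bound every error by a small fraction of a truncated total curvature, plus a constant.

Besides standard elliptic theory and complex analysis, we use two published theorems.

**(MR)** [R, MR1, MR2] A complete embedded minimal surface in $\mathbb R^3$ with bounded curvature is properly embedded and has an embedded tubular neighbourhood of fixed radius. In particular, its area in a Euclidean ball of radius $R\ge1$ is at most $CR^3$.

**(QD)** [MPR3, Theorem 1.2] A complete embedded minimal surface in $\mathbb R^3$ with compact, possibly empty, boundary on which $|x|\,|A|$ is bounded has finite total curvature. This is used only for Theorem C(2).

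We also use that a positive solution of $\Delta u+Qu\le0$ gives $\int Q\varphi^2\le\int|\nabla\varphi|^2$, and that δ-stability lifts to covering spaces [FS].

**Notation.** $B_R(z)$ is a Euclidean ball and $B_R=B_R(0)$. We write $D_t(E)$ for the open *intrinsic* $t$-neighbourhood of a point or set $E$, and $|E|$ for area. A set is *$t$-separated* if its points have mutual intrinsic distances at least $t$. The letters $C,c$ denote universal positive constants unless a dependence is shown.

## 2. Intrinsic preliminaries

Let $M$ be a complete surface with $K\le0$, and let $P\subset M$ be finite and nonempty. Put $r=\operatorname{dist}(\cdot,P)$ and $V(t)=|D_t(P)|$. The following is Pogorelov's inequality with several centres.

**Lemma 2.1.** *For $t>0$ and each integer $k\ge1$,*

$$\frac{2k(2k-1)}{t^2}\int_{\{r<t\}}\Big(1-\frac rt\Big)^{2k-2}\le2\pi\,\#P+\int_{\{r<t\}}(-K)\Big(1-\frac rt\Big)^{2k}.$$

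*Proof.* For $p\in P$ and a unit vector $\theta\in T_pM$, let $l\in(0,t]$ be maximal such that $r(\exp_p x\theta)=x$ for $0\le x\le l$. The corresponding open segments are disjoint and cover $\{r<t\}$ up to a null set. The area element is $J\,dx\,d\theta$, where $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. Since $K\le0$, we have $J,J'\ge0$. The function $F=(1-x/t)^{2k}$ satisfies $F\ge0\ge F'$, so

$$\int_0^l(-KF-F'')J\,dx=\big[J'F-JF'\big]_0^l\ge-1.$$

Integrate in $\theta$ and sum over $p$. ∎

For a minimal surface in $\mathbb R^3$, the case $k=1$ reads

$$\frac{4V(t)}{t^2}\le4\pi\,\#P+\int|A|^2\Big(1-\frac rt\Big)_+^2.\tag{2.1}$$

We also need the logarithmic cutoff. Suppose that $V(t)\le\Theta t^2$ for $r_0\le t\le2^Nr_0$. Let $\varphi$ be $1-N^{-1}\log_2(r/r_0)$, truncated to take values in $[0,1]$. Then $\varphi$ has compact support and equals 1 on $D_{r_0}(P)$. Summing over dyadic annuli gives

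$$\int|\nabla\varphi|^2\le\frac{4\Theta}{N(\log2)^2}\le\frac{9\Theta}N.\tag{2.2}$$

In particular, quadratic area growth implies parabolicity. By (1.1), a parabolic δ-stable minimal surface is flat.

**Lemma 2.2** (Kawai). *If $M$ is complete, $K\le0$, and $-\Delta+aK\ge0$ for some $a>1/4$, then $M$ is parabolic.*

*Proof.* Let $P$ be a single point, and choose $k$ with $2ak(2k-1)>k^2$. Testing with $(1-r/t)_+^k$ and using Lemma 2.1, we get

$$\big(2ak(2k-1)-k^2\big)\,t^{-2}\int_{\{r<t\}}(1-r/t)^{2k-2}\le2\pi a.$$

Thus $V(t/2)\le C(a)t^2$ for all $t$. ∎

## 3. Properly embedded surfaces

This section proves the main case of Theorem A.

**Theorem 3.1.** *Let $\Sigma\subset\mathbb R^3$ be a properly embedded δ-stable minimal surface, where $\delta>0$. If $\int_{\Sigma\cap B_R}|A|^2$ grows at most polynomially in $R$, then $\Sigma$ is a plane.*

Assume throughout the section that $\Sigma$ is properly embedded, δ-stable and not flat. It is then complete and has a unit normal $\nu$. By properness, separated sets that are bounded in $\mathbb R^3$ are finite. Define

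$$\tau(R,t)=\int_{\Sigma\cap B_R\cap\{|A|\ge1/t\}}|A|^2,\qquad T(R)=\tau(R,R).$$

The function $\tau$ is nondecreasing in both variables. Define the regularity scale

$$\rho(x)=\sup\{t>0:\ |A|\le1/t\text{ on }D_t(x)\}.$$

It is positive, finite, and 1-Lipschitz for the intrinsic distance.

### 3.1 Three standard local facts

**(F1)** $|D_t(x)|\ge\pi t^2$.

This is the intrinsic monotonicity formula. The position vector from $x$ has tangential divergence 2, and its length is at most the intrinsic distance from $x$. So $V(t)=|D_t(x)|$ satisfies $2V\le tV'$.

**(F2)** (Compare [CS].) There is a universal $\varepsilon_0>0$ such that $|A|(x)\ge1/t$ implies

$$\int_{D_t(x)\cap\{|A|\ge1/(2t)\}}|A|^2\ge\varepsilon_0.$$

Indeed, let $y$ maximize $(t-\operatorname{dist}(x,y))|A|(y)$ on $\overline{D_t(x)}$, and put $\lambda=|A|(y)$. Then $\lambda\ge1/t$, and $|A|\le2\lambda$ on $D_{1/(2\lambda)}(y)\subset D_t(x)$. Interior estimates give $|\nabla A|\le C\lambda^2$ on $D_{1/(4\lambda)}(y)$. Hence $|A|\ge\lambda/2$ on $D_{c/\lambda}(y)$, and (F1) applies.

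**(F3)** There is a universal $\kappa\in(0,1/100)$ with the following property. Let $S\subset\Sigma\cap B_{\kappa s}(z)$ be a nonempty finite set on which $\rho\ge s$. In suitable Euclidean coordinates centred at $z$, there are functions $h_1<\dots<h_m$ on the disc of radius $10\kappa s$, with $|\nabla h_j|\le1/10$, whose graphs lie in $\Sigma$. Each graph meets $S$, and together they cover $S$.

Indeed, near each $x\in S$ the surface contains a graph over a disc of radius $cs$ in $T_x\Sigma$, with Hessian at most $C/s$. If two of these tangent planes made an angle larger than a suitable multiple of $\sqrt\kappa$, the graphs would cross transversally, contradicting embeddedness. So for small $\kappa$ they all contain graphs of small slope over one common disc. By embeddedness, the set where two such graphs agree is open and closed. The distinct graphs are therefore ordered.

Each graph in (F3) has intrinsic diameter less than $s$ and area less than $s^2$. It contains $D_{\kappa s}(x)$ for every $x\in S$ lying on it. The intrinsic distance between two of its points is at most twice the distance between their projections.

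### 3.2 Curvature does not concentrate

The first lemma is a logarithmic variant of the Schoen–Simon–Yau argument [SSY].

**Lemma 3.2.** *For $0<t<R$,*

$$\tau(R,t)\le\frac{C(\delta)}{\log^2(R/t)}\,T(2R).$$

*Proof.* Let $v=\max\{\log(R|A|),0\}$, which is locally Lipschitz. Simons' identity in $\mathbb R^3$ gives $\Delta v=-|A|^2$ on $\{v>0\}$. Let $0\le\varphi\le1$ equal 1 on $B_R$ and 0 outside $B_{2R}$, with $|\nabla\varphi|\le1/R$. Multiply the identity by $(v-\epsilon)_+\varphi^2$, integrate by parts, and let $\epsilon\downarrow0$. Together with (1.1), this gives

$$\delta\int|A|^2v^2\varphi^2\le\int|\nabla(v\varphi)|^2=\int|A|^2v\varphi^2+\int v^2|\nabla\varphi|^2.$$

All integrands vanish almost everywhere outside $B_{2R}\cap\{|A|>1/R\}$. On that set, use $v\le\frac\delta2v^2+\frac1{2\delta}$ in the first term on the right and $v\le R|A|$ in the second. We obtain

$$\frac\delta2\int|A|^2v^2\varphi^2\le\Big(1+\frac1{2\delta}\Big)T(2R).$$

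Finally, $v\ge\log(R/t)$ wherever $|A|\ge1/t$. ∎

**Lemma 3.3.** *For all $R,t>0$,*

$$|\{\rho<t\}\cap B_R|\le Ct^2\,\tau(R+4t,3t).$$

*Proof.* We may assume that the set on the left is nonempty. Let $Z$ be a maximal $2t$-separated subset of $\{|A|\ge1/t\}\cap B_{R+t}$. If $\rho(x)<t$, then $D_t(x)$ contains a point where $|A|>1/t$. Hence

$$\{\rho<t\}\cap B_R\subset D_{3t}(Z)\subset B_{R+4t}.$$

By (F2), $\varepsilon_0\,\#Z\le\tau(R+2t,2t)$. Apply (2.1) to $Z$ with radius $3t$, and split the integral according to whether $|A|<1/(3t)$. For $V=|D_{3t}(Z)|$ this gives

$$\frac{4V}{(3t)^2}\le4\pi\,\#Z+\frac V{(3t)^2}+\tau(R+4t,3t).$$

The lemma follows. ∎

### 3.3 From δ-stability to approximate ½-stability

**Proposition 3.4.** *For every $\varepsilon>0$ there is $C(\delta,\varepsilon)$ with the following property. For every $R>0$ and every Lipschitz $f:\Sigma\to[0,1]$ with compact support in $\Sigma\cap B_R$,*

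$$\int|A|^2f^2\le2\int|\nabla f|^2+\frac1{R^2}\int f^2+\varepsilon\,T(6R)+C(\delta,\varepsilon).$$

*Proof.* Let $\sigma\in(0,1/16)$ and $\eta\in(0,\kappa/4)$ be constants, to be chosen at the end. Put $s=\sigma R$ and $\ell=\kappa s/4$, so that $\eta s<\ell$. Define the distance to the next sheet by

$$u(x)=\inf\{t>0:\ x+t\nu(x)\in\Sigma\}\in(0,\infty].$$

When $u(x)<\infty$, put $y(x)=x+u(x)\nu(x)\in\Sigma$. The open segment from $x$ to $y(x)$ misses $\Sigma$. The good set is

$$\mathcal G=\{x:\ \rho(x)>s,\quad u(x)<\eta s,\quad\rho(y(x))>s\}.$$

**Step 1. The set $\mathcal G$ is open, and every Lipschitz $\varphi$ with compact support in $\mathcal G$ satisfies**

$$\int|A|^2\varphi^2\le\int|\nabla\varphi|^2+\frac{C\eta}{s^2}\int\varphi^2.\tag{3.1}$$

Rescale so that $s=1$, and fix $x\in\mathcal G$. Apply (F3) with $z=x$ and $S=\{x,y(x)\}$. The two points lie on different graphs. The graph through $y(x)$ contains the normal graph over $D_\kappa(x)$ of a smooth function $w$ with $0<w\le\kappa$ and $w(x)=u(x)$. Interior estimates for minimal graphs bound the derivatives of $w$ by universal constants.

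The segment $[x,y(x)]$ meets the closed submanifold $\Sigma$ only at its endpoints, and does so transversally. The same is therefore true of nearby normal segments, so $u=w$ near $x$. Thus $\mathcal G$ is open and $u$ is smooth on it.

The minimal surface equation for the normal graph has the form

$$a^{ij}(p,w,\nabla w)\nabla_{ij}w+b(p,w,\nabla w)=0,\qquad b(p,0,0)=0,$$

and its linearization at $w=0$ is $\Delta+|A|^2$. In particular, $w$ is a positive solution of a homogeneous linear uniformly elliptic equation whose coefficients have universal $C^1$ bounds. The Harnack and Schauder estimates give $|\nabla w|+|\nabla^2w|\le Cw$ at $x$. The nonlinear terms are at least quadratic, so

$$\big|\Delta w+|A|^2w\big|\le Cw^2\le C\eta w\quad\text{at }x.$$

Undoing the scaling, we have $\Delta u+(|A|^2-C\eta s^{-2})u\le0$ on $\mathcal G$. Since $u>0$, (3.1) follows.

**Step 2. The bad set is small.** The set $(\Sigma\cap B_R)\setminus\mathcal G$ is contained in $E=E_1\cup E_2\cup E_3$, where

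$$\begin{aligned}
E_1&=\{x\in\Sigma\cap B_R:\ \rho(x)<3s\},\\
E_2&=\{x\in\Sigma\cap B_R:\ \rho(x)\ge3s,\ u(x)<\eta s,\ \rho(y(x))\le s\},\\
E_3&=\{x\in\Sigma\cap B_R:\ \rho(x)\ge3s,\ u(x)\ge\eta s\}.
\end{aligned}$$

Put $U=D_{2\ell}(E)\subset B_{2R}$. We claim that

$$s^{-2}|U|\le C\,\tau(3R,12s)+C(\sigma\eta)^{-3}.\tag{3.2}$$

Let $W=\{\rho<4s\}\cap B_{2R}$. Then $D_{2\ell}(E_1)\subset W$, and Lemma 3.3 gives $|W|\le Cs^2\tau(3R,12s)$. For $i=2,3$, let $P_i$ be a maximal $\ell$-separated subset of $E_i$. Then $D_{2\ell}(E_i)\subset D_{3\ell}(P_i)$, and by (F3) the latter set has area at most $s^2\,\#P_i$. So it suffices to prove

$$\#P_2\le Cs^{-2}|W|,\qquad\#P_3\le C(\sigma\eta)^{-3}.$$

*The bound for $P_2$.* For $x\in P_2$, the ball $D_\ell(y(x))$ lies in $W\cap\{\rho<2s\}$ and has area at least $\pi\ell^2$. It suffices to show that these balls have bounded overlap.

Fix $z\in\Sigma$ such that $S=\{x\in P_2:z\in D_\ell(y(x))\}$ is nonempty. For $x\in S$, join $z$ to $y(x)$ by a minimizing geodesic in $\Sigma$, and continue along the straight segment to $x$. This path has length less than $2\ell$, so it stays in $B_{\kappa s}(z)$.

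Apply (F3) to $S$. Each resulting graph meets $S$ and has diameter less than $s$, so $\rho>2s$ on it. The geodesic part of our path lies in $\{\rho<2s\}$, and the open segment misses $\Sigma$. Hence the path meets the graphs only at its endpoint $x$.

The ordered graphs cut the vertical cylinder over their common disc into regions, each bounded by at most two graphs. We have shown that all of $S$ lies on the boundary of the region containing $z$. So $S$ lies on at most two graphs. Each graph contains at most $C$ points of an $\ell$-separated set. Thus $\#S\le C$.

*The bound for $P_3$.* Suppose that distinct points $x,x'\in P_3$ satisfy $|x-x'|<\eta s/3$ and $\nu(x)\cdot\nu(x')>0$. Apply (F3) to $\{x,x'\}$. The points lie on different graphs, because their intrinsic distance is at least $\ell$. After reflecting and relabelling if necessary, both normals point upward and $x$ is on the lower graph.

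Consider the vertical height of $x+t\nu(x)$ above the upper graph. At $t=0$ it lies in $[-1.1|x-x'|,0)$, and its derivative in $t$ is at least $1/2$. So it vanishes at some $t$ with $0<t\le2.2|x-x'|<\eta s$. This contradicts $u(x)\ge\eta s$.

Now partition $B_R$ into at most $C(\sigma\eta)^{-3}$ sets of diameter less than $\eta s/3$, and partition $\mathbb S^2$ into at most $C$ sets of diameter less than 1. Each product of two such sets contains $(x,\nu(x))$ for at most one $x\in P_3$. This completes the proof of (3.2).

**Step 3. Cutting off the bad set.** Let

$$\zeta=\min\big\{1,\ (\operatorname{dist}(\cdot,E)/\ell-1)_+\big\},$$

with $\zeta=1$ if $E$ is empty. Then $f\zeta$ has compact support in $\mathcal G$. Also $\zeta=1$ outside $U$, and $|\nabla\zeta|\le1/\ell$. By (3.1),

$$\int|A|^2f^2\le2\int|\nabla f|^2+\frac{2|U|}{\ell^2}+\frac{C\eta}{s^2}\int f^2+\int_U|A|^2.$$

The last term is at most $s^{-2}|U|+\tau(2R,s)$. By (3.2) and Lemma 3.2,

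$$\int|A|^2f^2\le2\int|\nabla f|^2+\frac{C\eta}{\sigma^2R^2}\int f^2+\frac{C(\delta)\,T(6R)}{\log^2(1/(4\sigma))}+\frac C{(\sigma\eta)^3}.$$

First choose $\sigma$ so that the coefficient of $T(6R)$ is at most $\varepsilon$. Then choose $\eta$ so that $C\eta\le\sigma^2$. ∎

### 3.4 Proof of Theorem 3.1

Fix an integer $N=N(\delta)$ with

$$\frac9N\Big(\frac{4\pi}{\varepsilon_0}+1\Big)\le\delta,\tag{3.3}$$

and put $L=2^{N+1}$ and $\Lambda=12L$. We claim that, for all $\varepsilon>0$ and $R>0$,

$$T(R)\le\varepsilon\,T(\Lambda R)+C(\delta,\varepsilon).\tag{3.4}$$

It is essential that $\Lambda$ does not depend on $\varepsilon$.

Denote the right side of (3.4) by $\mathcal E$, with the constant from Proposition 3.4. We may assume $T(R)>0$. Let $P$ be a maximal $2R$-separated subset of $\{|A|\ge1/R\}\cap B_R$, and put

$$I=\int_{D_{2R}(P)}|A|^2.$$

Maximality gives $T(R)\le I$, and (F2) gives $\varepsilon_0\,\#P\le I$.

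Let $r=\operatorname{dist}(\cdot,P)$ and $V(t)=|D_t(P)|$. For $0<t\le LR$, the function $f=(1-r/t)_+$ has compact support in $B_{2LR}$. Combining (2.1) with Proposition 3.4 at radius $2LR$, we get

$$\frac{4V(t)}{t^2}-4\pi\,\#P\le\int|A|^2f^2\le\frac{2V(t)}{t^2}+\frac{V(t)}{t^2}+\mathcal E.$$

Thus $V(t)\le(4\pi I/\varepsilon_0+\mathcal E)\,t^2$ for $t\le LR$. Now use the logarithmic cutoff (2.2), with $r_0=2R$, in (1.1):

$$\delta I\le\frac9N\Big(\frac{4\pi I}{\varepsilon_0}+\mathcal E\Big).$$

By (3.3) this forces $I\le\mathcal E$, which proves (3.4).

By hypothesis, $T(R)=O(R^d)$ as $R\to\infty$ for some $d\ge0$. Take $\varepsilon=\Lambda^{-d-1}$ and iterate (3.4):

$$T(R)\le\varepsilon^j\,T(\Lambda^jR)+2C(\delta,\varepsilon).$$

Letting $j\to\infty$ shows that $T$ is bounded. By monotone convergence,

$$\int_\Sigma|A|^2=\lim_{R\to\infty}T(R)<\infty.$$

By (2.1) with a single centre, $\Sigma$ has quadratic intrinsic area growth. Then (2.2) and (1.1) give $A\equiv0$, a contradiction. ∎

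## 4. Proofs of Theorems A and C

**Proof of Theorem C(1).** Suppose the estimate fails for some δ. Pick points as in (F2), translate and rescale. We obtain embedded δ-stable minimal surfaces $\Sigma_j\ni0$ such that $D_j(0)$ has compact closure, $|A|\le2$ on $D_j(0)$, and $|A|(0)=1$.

A subsequence converges smoothly, in the pointed sense, to a complete nonflat minimal immersion $X:M\to\mathbb R^3$ with $|A|\le2$. That is, there are an exhaustion $\Omega_j$ of $M$ and embeddings $\Phi_j:\Omega_j\to\Sigma_j\subset\mathbb R^3$ converging smoothly to $X$ on compact sets. Transplanting test functions by $\Phi_j$ shows that $M$ is δ-stable.

We claim that $X$ is injective. This is the usual argument that higher multiplicity implies stability; compare [MPR2, Lemma 4.2]. Suppose that

$$M'=\{(x,x')\in M\times M:\ x\ne x',\ X(x)=X(x')\}$$

is nonempty. Two minimal discs through a common point either coincide near it or cross transversally at nearby points. A transversal crossing would persist under $\Phi_j$, which is impossible. So for $(x,x')\in M'$, the germs of $X$ at $x$ and $x'$ have the same image.

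It follows that $M'$ is a surface, closed in $M\times M$. Both projections to $M$ are local isometries for the metric induced from $\mathbb R^3$, and this metric is complete. Let $\widetilde M$ be the universal cover of a component of $M'$. The projections give coverings $\pi_1,\pi_2:\widetilde M\to M$ that differ at every point. The map

$$Y=X\circ\pi_1=X\circ\pi_2$$

is a complete, two-sided, nonflat minimal immersion.

Both $\Phi_j\circ\pi_1$ and $\Phi_j\circ\pi_2$ converge to $Y$. Over any compact domain, and for large $j$, they are therefore normal graphs over $Y$ of functions $w_j^1,w_j^2\to0$, up to reparametrizations converging to the identity. Since $\Phi_j$ is injective and $\pi_1\ne\pi_2$ everywhere, $w_j^1-w_j^2$ has no zeros on that domain for large $j$.

Normalize this difference to equal 1 at a fixed point. By the Harnack and Schauder estimates, a subsequence converges to a positive solution of $\Delta w+|A|^2w=0$ on $\widetilde M$. So $Y$ is stable, and hence flat by Lemma 2.2 and (1.1). This contradiction proves the claim.

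Thus $M$ is complete and embedded, with bounded curvature. By (MR) it is proper and $\int_{M\cap B_R}|A|^2=O(R^3)$. Theorem 3.1 says that it is a plane, a contradiction. ∎

**Proof of Theorem A.** In $\mathbb R^3$, let $r\to\infty$ in Theorem C(1). A general complete flat 3-manifold is covered by $\mathbb R^3$. A component of the lift of $\Sigma$ is a complete embedded minimal surface covering $\Sigma$. It is δ-stable, and hence a plane. ∎

**Proof of Theorem C(2).** Let $Z$ be a nonempty compact set containing the boundary, outside which the surface is δ-stable. Part (1) gives $|A|(x)\le C(\delta)/\operatorname{dist}(x,Z)$ outside $Z$. Moreover, $|A|$ is bounded on the compact set $\overline{D_1(Z)}$, and $|x|\le\operatorname{dist}(x,Z)+\max_{z\in Z}|z|$. So $|x|\,|A|$ is bounded, and (QD) applies. ∎

## 5. Immersed surfaces: proof of Theorem B

The idea is that stability with δ close to $1/8$ would force the curvature measure to be close, on average, to hyperbolic area. Holomorphicity of the Gauss map rules this out.

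Put $\varepsilon_1=2\cdot10^{-12}$ and $a=\frac14-\varepsilon_1$. Suppose that $\Sigma$ is complete, nonflat and $\frac a2$-stable. Pass to the universal cover. It is noncompact and cannot be parabolic, so it is conformally the unit disc.

In this section $\nabla$, $\Delta$, distances and integrals refer to the hyperbolic metric $h=4(1-|z|^2)^{-2}|dz|^2$. Write the induced metric as $g=e^{2\omega}h$. Let $G$ be the meromorphic Gauss map, and set

$$\mu=-K_ge^{2\omega}=\frac{(1-|z|^2)^2|G'|^2}{(1+|G|^2)^2}.$$

The conformal change formula and the conformal invariance of the Dirichlet integral give

$$\Delta\omega=\mu-1,\qquad a\int\mu\varphi^2\le\int|\nabla\varphi|^2.\tag{5.1}$$

Let $\mathcal A$ be the algebra of smooth functions on the disc that are bounded together with each of their covariant derivatives.

The compositions of $G$ with automorphisms of the disc form a normal family. Otherwise Zalcman's lemma [Z] would give, as a locally uniform limit of rescalings, a nonconstant meromorphic function $G_\infty$ on $\mathbb C$. By (5.1) it would satisfy

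$$a\int_{\mathbb C}\varphi^2\,G_\infty^*(dA_{\mathbb S^2})\le\int_{\mathbb C}|d\varphi|^2$$

for all compactly supported $\varphi$. This is impossible because $\mathbb C$ is parabolic.

Hence every covariant derivative of $G$, viewed as a map from the hyperbolic plane to $\mathbb S^2$, is bounded. In particular $\mu\in\mathcal A$, and the inequality in (5.1) extends to all $\varphi\in W^{1,2}$.

### 5.1 A mean that detects completeness

The proof of the next lemma replaces a weight by an average at bounded cost. This device is familiar from interpolation theory [BO].

**Lemma 5.1.** *There is a positive linear functional $m$ on bounded measurable functions, with $m(1)=1$ and $m(\mu)\ge1$, such that for all $F,\psi\in\mathcal A$,*

$$m(\Delta F)=0,\qquad a\,m(\mu\psi^2)\le\tfrac14m(\psi^2)+m(|\nabla\psi|^2).\tag{5.2}$$

*Proof.* For $s>1$ and a point $p$, put $r=\operatorname{dist}(p,\cdot)$ and define

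$$k_s=\frac{s-1}{4\pi}\cosh^{-2s}(r/2),\qquad M_sF(p)=\int k_sF.$$

Direct computation gives

$$\int_{\{r>t\}}k_s=\cosh^{2-2s}(t/2),\qquad|\nabla\log k_s|\le s,\qquad\Delta k_s=s(s-1)(k_s-k_{s+1}).$$

In particular $\int k_s=1$. Since $k_s$ and $\nabla k_s$ are $O(e^{-sr})$, we may integrate by parts to get

$$|M_s(\Delta F)|\le2s(s-1)\sup|F|\qquad(F\in\mathcal A).\tag{5.3}$$

Testing (5.1) with $\psi\sqrt{k_s}$ gives

$$aM_s(\mu\psi^2)\le\frac{s^2}4M_s(\psi^2)+M_s(|\nabla\psi|^2)-\frac12M_s\big(\Delta(\psi^2)\big).\tag{5.4}$$

We claim that $\sup_pM_s\mu(p)\ge1$ for every $s>1$. Suppose instead that $M_s\mu\le\theta$ everywhere, with $0<\theta<1$. The radial kernel

$$\Gamma(r)=-\int_r^\infty\frac{\cosh^{2-2s}(t/2)}{2\pi\sinh t}\,dt$$

has a logarithmic pole and is $O(e^{-sr})$ at infinity. So it is integrable on the hyperbolic plane. Its distributional Laplacian is the Dirac mass at $p$ minus $k_s$. Therefore

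$$b(p)=\int\Gamma(\operatorname{dist}(p,\cdot))\,\mu$$

is bounded and satisfies $\Delta b=\mu-M_s\mu$. It is smooth by elliptic regularity.

The metric $\tilde g=e^{-2b}g$ is complete, since $b$ is bounded. Its curvature satisfies

$$-K_{\tilde g}\,dA_{\tilde g}=(1+\Delta\omega-\Delta b)\,dA_h=M_s\mu\,dA_h.$$

So $K_{\tilde g}\le0$. The bottom of the spectrum of the hyperbolic plane is $1/4$, so

$$\int|\nabla\varphi|^2\ge\frac14\int\varphi^2\ge\frac1{4\theta}\int(-K_{\tilde g})\varphi^2\,dA_{\tilde g}.$$

Lemma 2.2 applied to $\tilde g$ now says that the disc is parabolic, which is false. This proves the claim.

Choose $s_j\downarrow1$ and points $p_j$ with $M_{s_j}\mu(p_j)\ge1-1/j$. Define $m(F)$ as the limit of $M_{s_j}F(p_j)$ along a fixed free ultrafilter. Then (5.3) and (5.4) give (5.2). ∎

### 5.2 The curvature density must oscillate

Put $q=|\nabla\mu|^2/\mu$ and $H=q+\frac12(1+\mu)^2$.

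**Lemma 5.2.** *The function $q$ extends to an element of $\mathcal A$, and*

$$\Delta\mu=q-2\mu(1+\mu),\qquad\Delta\log H\ge4\mu-(7+14\mu)\frac qH.\tag{5.5}$$

*Proof.* Write $\partial=\partial/\partial z$. For real $F$ we have $\Delta F=(1-|z|^2)^2\partial\bar\partial F$ and $|\nabla F|^2=(1-|z|^2)^2|\partial F|^2$. Differentiating $\log\mu$ shows that $q=|S|^2$, where

$$S=\frac{(1-|z|^2)^2}{1+|G|^2}\left(G''-\frac{2\bar zG'}{1-|z|^2}-\frac{2\bar G\,(G')^2}{1+|G|^2}\right).$$

By applying isometries of the disc and the sphere, we may compute at $z=0$ and assume $G(0)=0$. Let $\alpha,\beta,\gamma$ denote $G'(0),G''(0),G'''(0)$. At the origin,

$$\mu=|\alpha|^2,\qquad q=|\beta|^2,\qquad\partial\mu=\bar\alpha\beta,\qquad\Delta\mu=|\beta|^2-2|\alpha|^2-2|\alpha|^4.$$

This proves the first identity. It also shows that $q$ is a constant multiple of $|\nabla dG|^2$, so $q\in\mathcal A$.

Expanding $S$ at the origin gives

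$$S=\beta,\qquad\partial S=\gamma,\qquad\bar\partial S=-2(1+\mu)\alpha,\qquad\partial\bar\partial S=-(4+5\mu)\beta.$$

Therefore

$$\partial q=\gamma\bar\beta-2(1+\mu)\bar\alpha\beta,\qquad\Delta q=|\gamma|^2+4\mu(1+\mu)^2-(8+10\mu)q,$$

and so

$$\partial H=\gamma\bar\beta-(1+\mu)\bar\alpha\beta,\qquad\Delta H=|\gamma|^2+2\mu(1+\mu)^2-(7+8\mu)q.$$

By Cauchy–Schwarz,

$$|\nabla H|^2\le\Big(|\gamma|\sqrt q+\sqrt{2\mu q}\cdot\frac{1+\mu}{\sqrt2}\Big)^2\le(|\gamma|^2+2\mu q)H.$$

Thus

$$H\,\Delta\log H\ge2\mu(1+\mu)^2-(7+10\mu)q=4\mu H-(7+14\mu)q.\qquad∎$$

Define

$$\chi=\frac{\mu-1}{\mu+1},\qquad\bar\mu=m(\mu)\ge1,\qquad\mathcal V=m\big((1+\mu)\chi^2\big)=m\big((\mu-1)\chi\big).$$

Note that $\chi\in\mathcal A$ and $|\chi|\le1$.

Let $\zeta$ be smooth on $[0,\infty)$ with $\zeta(0)=0$, and put $F(t)=\int_0^t\zeta(x)x^{-1}dx$. By (5.5), $\Delta(F(\mu))=\zeta'(\mu)q-2(1+\mu)\zeta(\mu)$. Hence (5.2) gives

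$$m\big(\zeta'(\mu)\,q\big)=2\,m\big((1+\mu)\zeta(\mu)\big).\tag{5.6}$$

**Lemma 5.3.** $\mathcal V\ge\bar\mu/80000$.

*Proof.* Since $H\ge1/2$, we have $\log H\in\mathcal A$. Applying $m$ to the inequality in (5.5) gives

$$\tfrac27\,\bar\mu\le m\big((1+\mu)q/H\big).\tag{5.7}$$

Let $J$ be the interval of values of $\mu$ for which $|\chi|\le1/100$. Then $\int_J(1+x)^{-1}dx=\log\frac{101}{99}$. Since $q/H\le\min\{2q/(1+\mu)^2,\,1\}$, we have pointwise

$$\frac{(1+\mu)q}H\le\frac{2q}{1+\mu}\mathbf 1_J(\mu)+10^4(1+\mu)\chi^2.$$

In (5.6), let $\zeta'$ be a smooth majorant of $\mathbf 1_J(x)/(1+x)$ whose integral is arbitrarily close to $\log\frac{101}{99}$. Since $m(1+\mu)\le2\bar\mu$, we get

$$m\Big(\frac q{1+\mu}\mathbf 1_J(\mu)\Big)\le4\bar\mu\log\frac{101}{99}.$$

So (5.7) gives

$$10^4\,\mathcal V\ge\Big(\frac27-8\log\frac{101}{99}\Big)\bar\mu\ge(0.2857-0.1601)\,\bar\mu>\frac{\bar\mu}8.\qquad∎$$

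### 5.3 Conclusion

We have

$$|\nabla\chi|^2=\frac{4\mu q}{(1+\mu)^4}\le\frac q{(1+\mu)^2}.$$

So (5.6) with $\zeta(x)=x/(1+x)$ gives $m(|\nabla\chi|^2)\le2\bar\mu$.

Take $\psi=1+t\chi$ in (5.2), with $t=10^{-6}$. Since $a=\frac14-\varepsilon_1$,

$$\tfrac14\,m\big((\mu-1)\psi^2\big)\le\big(\varepsilon_1(1+t)^2+2t^2\big)\bar\mu<5\cdot10^{-12}\,\bar\mu.$$

On the other hand, $(\mu-1)\chi\ge0$ and $|\chi|\le1$, so

$$m\big((\mu-1)\psi^2\big)=(\bar\mu-1)+2t\mathcal V+t^2m\big((\mu-1)\chi^2\big)\ge(2t-t^2)\mathcal V.$$

By Lemma 5.3,

$$\tfrac14\,m\big((\mu-1)\psi^2\big)\ge\frac{2t-t^2}{320000}\,\bar\mu>6\cdot10^{-12}\,\bar\mu.$$

This contradiction proves Theorem B. ∎
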